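\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{property}[theorem]{Property}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\nys}[1]{A\langle #1\rangle}

\title{Sieved determinantal sampling:\\ Near-optimal approximation of a kernel matrix in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A rank-$k$ Nystr\"om approximation of an $N\times N$ positive-semidefinite (psd) matrix consists of $k$ columns and a $k\times k$ core. Existing methods that choose the columns with a relative-error guarantee take about $k^2N$ operations in the worst case, or $k^{\omega-1}N$ with fast matrix multiplication.

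This paper shows that the columns can be chosen in time proportional to the cost of reading them. For each fixed $\beta>0$, we give an algorithm that uses $O(kN+k^{\omega+\beta})$ expected operations on every psd input. Its output is a sample from the $k$-determinantal point process, up to total variation distance $N^{-c}$ for any fixed $c$. Its expected trace error is within a factor $1+\varepsilon$ of the best rank-$r$ error once $k\ge r/\varepsilon+r$. The same technique computes ridge leverage scores and solves restricted kernel ridge regression in $\Ot(dN+d^\omega)$ operations, where $d$ is the effective dimension.
\end{abstract}

\section{Motivation}

A kernel method describes $N$ data points by an $N\times N$ psd matrix of similarities. When $N$ is large, one evaluates only $k$ columns of this matrix and works with the Nystr\"om approximation that they determine. The approximation is cheap to use, since multiplying it with a vector takes $O(kN)$ operations. The hard part is deciding which columns to evaluate.

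Chen, Epperly, Tropp \& Webber~\cite{CETW} asked for the best algorithm for this task. Their answer, randomly pivoted Cholesky (RPCholesky), reads $(k+1)N$ entries, has nearly optimal accuracy, and performs $O(k^2N)$ arithmetic operations. Its competitors have at least the same worst-case arithmetic cost, for a common reason. They measure how well each of the $N$ points is explained by the current columns, and one measurement takes $k^2$ operations. \textbf{Choosing good columns has been $k$ times more expensive than reading them.} Fast matrix multiplication reduces this factor but does not remove it.

We therefore ask: \textbf{Can near-optimal columns be found in the time that it takes to read them?} There are three targets.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item \textbf{Entry evaluations.} The algorithm should read $O(kN)$ entries.
\item \textbf{Arithmetic.} It should perform $O(kN)$ operations, plus the cost of inverting a $k\times k$ matrix, whatever the spectrum of the input.
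\item \textbf{Approximation quality.} It should match the error bound of determinantal point process (DPP) sampling, which is the strongest bound among the methods compared in~\cite{CETW}.
\end{enumerate}

\textbf{All three targets can be met at once}, up to an arbitrarily small increase in the exponent of the terms that do not involve $N$. The key is that a random combination of $k$ data points can be measured as cheaply as one data point, provided that we also read their $k\times k$ diagonal block. We offer two main contributions:
\begin{enumerate}\setlength{\itemsep}{0pt}
\item \textbf{Linear-time column selection.} We sample a $k$-DPP in $O(kN+k^{\omega+\beta})$ operations. The best previous bound that we know is $\Ot(k^{\omega-1}N)$~\cite{ALV}. The new leading term has no logarithmic factor and does not rely on fast matrix multiplication.
\item \textbf{Nearly linear-time kernel learning.} We obtain the same kind of speedup for spectral approximation, ridge leverage scores, and restricted kernel ridge regression.
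\end{enumerate}

\subsection{Plan for paper}
Section~\ref{sec:alg} presents the algorithm and the main theorem, and Section~\ref{sec:history} discusses earlier work. Section~\ref{sec:apps} gives the applications, Section~\ref{sec:analysis} contains the proofs, and Section~\ref{sec:end} concludes. Appendix~\ref{app:dense} collects the dense subroutines.

\subsection{Notation}
The input is a psd matrix $A\in\mathbb{C}^{N\times N}$ and an integer $1\le k<N$. We write $[N]=\{1,\dots,N\}$, and $A(S,T)$ is the submatrix with rows $S$ and columns $T$. For a psd matrix $M$, let $\lambda_j(M)$ be the $j$th largest eigenvalue and $e_j(M)$ the $j$th elementary symmetric polynomial of the eigenvalues. The best rank-$r$ trace error is $\tau_r(M)=\sum_{j>r}\lambda_j(M)$.

Expressions with a zero ridge are understood as limits. Thus $y^*M^{-1}y=\lim_{\lambda\downarrow0}y^*(M+\lambda I)^{-1}y$, which is $+\infty$ outside the range of $M$. The \emph{effective dimension} is $d(M,\lambda)=\tr M(M+\lambda I)^{-1}$, so $d(M,0)=\rank M$. We also use two ridge levels:
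\[
\mu_j(M)=\min\{\lambda\ge0: d(M,\lambda)\le j\},\qquad
\sigma_j(M)=\begin{cases}e_{j+1}(M)/e_j(M),&\rank M>j,\\ 0,&\text{otherwise.}\end{cases}
\]

We work in exact arithmetic, including square roots and comparisons. Evaluating an entry or drawing a uniform or Gaussian number counts as one operation. Fix any $\omega\in(2,3]$ for which $n\times n$ matrices can be multiplied in $O(n^\omega)$ operations; the classical method has $\omega=3$. The symbol $\Ot$ hides powers of $\log N$.

\section{Sieved Determinantal Sampling}\label{sec:alg}

After recalling the DPP error bound, we locate the arithmetic bottleneck and introduce a \emph{sieve} that avoids it. We then assemble the sampler and state its guarantees.

\subsection{Nystr\"om approximation and determinantal sampling}
An index set $S$ determines the Nystr\"om approximation
\begin{equation}\label{eq:nys}
\nys{S}=A(:,S)\,A(S,S)^\dagger A(S,:),
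\end{equation}
which we store as this product of three factors. The \emph{$k$-DPP} of $A$ selects a set of size $k$ with probability proportional to $\det A(S,S)$. If $\rank A<k$, we replace $k$ by the rank, and then $\nys{S}=A$. Guruswami \& Sinop~\cite{GS} proved that a $k$-DPP sample satisfies
\begin{equation}\label{eq:gs}
\E\tr(A-\nys{S})\le\frac{k+1}{k+1-r}\,\tau_r(A)\qquad\text{for every }r\le k.
\end{equation}
In the worst case, every method needs $r/\varepsilon$ columns to reach the error $(1+\varepsilon)\tau_r(A)$; see \cite[App.~C]{CETW}.

\subsection{Scores and their cost}
Write $A=X^*X$, where $X$ has columns $x_1,\dots,x_N\in\mathbb{C}^N$. The algorithm sees only the inner products of these vectors. For nonnegative weights $w$, define
\[
\Sigma_w=\sum\nolimits_i w_ix_ix_i^*,\qquad Q_w=\bigl[\sqrt{w_iw_j}\,A(i,j)\bigr]_{i,j\in\supp w}.
\]
These matrices have the same nonzero eigenvalues. We write $\Sigma_T$ when $w$ is the indicator of a set $T$, and $\Sigma=\Sigma_{[N]}$. The indices in $\supp w$ are called \emph{landmarks}. Given a ridge $\lambda\ge0$, the \emph{score} of a vector $y$ is
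\[
s(y)=y^*(\Sigma_w+\lambda I)^{-1}y\in[0,\infty].
\]
If $\Sigma_w$ is close to $\Sigma$, then $s(x_i)$ is close to the $i$th ridge leverage score. Set $b=(\sqrt{w_i}\,x_i^*y)_{i\in\supp w}$. For $\lambda>0$, the Woodbury identity gives
\begin{equation}\label{eq:score}
s(y)=\lambda^{-1}\bigl(\|y\|^2-b^*(Q_w+\lambda I)^{-1}b\bigr).
\end{equation}
For $\lambda=0$, the score is $\|Q_w^\dagger b\|^2$ if $\|y\|^2=b^*Q_w^\dagger b$, and it is infinite otherwise.

With $m$ landmarks, computing all $N$ scores takes $m^2N$ operations. A random projection would estimate the second term of \eqref{eq:score} faster, but only to a small relative error. That is useless when the two terms nearly cancel, and they do so whenever the low-rank approximation is good.

\subsection{The sieve}
Let $B$ be a block of at most $m$ indices, and consider a random combination $y=\sum_{i\in B}g_ix_i$. The vector $b$ is obtained from $A(\supp w,B)\,g$, and $\|y\|^2=g^*A(B,B)g$. \textbf{Hence $s(y)$ can be computed exactly in $O(m^2)$ operations, the cost of a single score.} We call this number a \emph{probe} of the block. It is unlikely to overlook any large score.

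\begin{property}[Probes]\label{prop:probe}
Let $F$ be a psd quadratic form or a score. Set $\xi=F(\sum_jg_jz_j)$, where the vectors $z_j$ are fixed and the $g_j$ are independent standard complex Gaussians. Then $\E\xi=\sum_jF(z_j)$, and
\[
\Prob\{\xi\le x\}\le x/F(z_i)\qquad\text{for all $x\ge0$ and all $i$ with $F(z_i)>0$.}
\]
\end{property}
\noindent To prove the inequality, condition on $g_j$ for $j\neq i$ and complete the square. This gives $\xi\ge F(z_i)|g_i-\zeta|^2$ for a constant $\zeta$, and the density of $g_i$ is at most $1/\pi$. Scores with $\lambda=0$ follow by taking a monotone limit.

Algorithm~\ref{alg:sieve} uses probes to select each index independently with probability
\begin{equation}\label{eq:p}
p_i=\min\{1,\,L\,s(x_i)\},
\end{equation}
without computing most of the $p_i$. We call the selected set a \emph{pool}. The integer $L$ is a tuning parameter shared by all our algorithms. Let $h$ be the least integer with $h\ge4$ and $L^h\ge N$, and set
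\[
q=\lceil C_1h\rceil,\qquad t=3(k+1),
\]
where $C_1$ is a large constant. The main choice is $L=\lceil N^\gamma\rceil$ with $\gamma$ small, so that $h$ and $q$ are constants.

\begin{algorithm}[t]
\caption{\textsc{Sieve}$(T,w,\lambda)$}\label{alg:sieve}
\textbf{Input:} Index set $T$; weights $w$ with at most $m$ landmarks; ridge $\lambda\ge0$\\
\textbf{Output:} Weights $v$, equal to $1/p_i$ on the pool and zero elsewhere
\begin{enumerate}\setlength{\itemsep}{0pt}
\item For $i\in T$, draw $u_i$ uniformly from $(0,1)$. Write $z_i=\sqrt{L/u_i}\,x_i$.
\item Partition $T$ into $\lceil|T|/m\rceil$ blocks of size at most $m$.
\item While blocks remain, process every block $B$ in the current generation:
\begin{enumerate}\setlength{\itemsep}{0pt}
\item If $B=\{i\}$, compute $s(x_i)$ and put $i$ in the pool if $s(z_i)\ge1$.
\item Otherwise, compute $q$ independent probes $s(\sum_{i\in B}g_iz_i)$. Discard $B$ if all of them are below $1/L$. If not, split $B$ into at most $L$ blocks of size at most $\lceil|B|/L\rceil$.
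\end{enumerate}
\end{enumerate}
\end{algorithm}

\subsection{Finding landmarks}
Algorithm~\ref{alg:land} finds the weights and the ridge that the sieve needs. It works through nested random subsets of the data, and each pool supplies the landmarks for the next subset. These pools have more than $O(k)$ elements. For that reason the loop stops at a subset of density $L^{-4}$, and the last pool is thinned before the full data set is touched.

\begin{algorithm}[t]
\caption{\textsc{Landmarks}}\label{alg:land}
\textbf{Input:} Psd matrix $A$; rank $k$\qquad\textbf{Output:} Weights $w$; ridge $\lambda$
\begin{enumerate}\setlength{\itemsep}{0pt}
\item Draw independent uniform labels $\zeta_i\in(0,1)$. Set $T_j=\{i:\zeta_i\le L^{j-h}\}$, $v=0$, and $\lambda=0$.
\item For $j=0,\dots,h-4$: update $v\leftarrow\textsc{Sieve}(T_j,v,\lambda)$, restart if $|\supp v|>L^4k$, and update $\lambda\leftarrow\max\{\lambda,\sigma_{3t}(Q_v)\}$.
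\item Draw $D\subseteq\supp v$ from the DPP with marginal kernel $L^{-4}I+(1-L^{-4})Q_v(Q_v+\lambda I)^{-1}$. Restart if $|D|>100k$. Let $w$ equal $v$ on $D$ and zero elsewhere.
\item Run $\textsc{Sieve}([N],w,\lambda)$ as a test. Restart if its pool has more than $L^{10}k$ elements.
\end{enumerate}
\end{algorithm}

\subsection{Sampling the columns}
Algorithm~\ref{alg:main} repeatedly merges the current sample with a fresh pool and resamples within the union. Its last step rejects grossly inaccurate outputs. Without this step, a rare failure could dominate the expected error when $\tau_k(A)$ is tiny.

\begin{algorithm}[t]
\caption{Sieved determinantal sampling}\label{alg:main}
\textbf{Input:} Psd matrix $A$; rank $k$; accuracy exponent $c$\qquad\textbf{Output:} $S$, $A(:,S)$, and $A(S,S)^\dagger$
\begin{enumerate}\setlength{\itemsep}{0pt}
\item Set $(w,\lambda)\leftarrow\textsc{Landmarks}$ and $S\leftarrow\emptyset$.
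\item Repeat $q$ times: draw a pool $\Pi$ by $\textsc{Sieve}([N],w,\lambda)$, and replace $S$ by a sample from the $k$-DPP of the matrix $[A(i,j)/\sqrt{p_ip_j}]_{i,j\in S\cup\Pi}$, using Lemma~\ref{lem:dense}.
\item Partition $[N]$ into $\lceil N/k\rceil$ blocks of size at most $k$. With $R=A-\nys{S}$ and a standard complex Gaussian vector $g$, compute $\xi=\sum_Bg(B)^*R(B,B)g(B)$.
\item Accept if $\xi\le3N^{2c+6}\sigma_k(A(\Pi,\Pi))$, where $\Pi$ is the last pool. Otherwise start over.
\end{enumerate}
\end{algorithm}

\subsection{Theoretical results}

\begin{theorem}[Linear-time Nystr\"om approximation]\label{thm:simple}
Fix $\beta>0$ and $c\ge2$. There is a randomized algorithm that, for every psd matrix $A$ and every $k<N$, returns a set $S$ with $|S|\le k$ and the factors in \eqref{eq:nys}, with the following properties.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(a)] In expectation, it evaluates $O(kN+k^{2+\beta})$ entries and performs $O(kN+k^{\omega+\beta})$ operations.
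\item[(b)] The law of $S$ is within total variation distance $N^{-c}$ of the $k$-DPP of $A$.
\item[(c)] For every $r\le k$,
\[
\E\tr(A-\nys{S})\le(1+N^{-c})\,\frac{k+1}{k+1-r}\,\tau_r(A).
\]
\end{enumerate}
In particular, $\E\tr(A-\nys{S})\le(1+\varepsilon)\tau_r(A)$ whenever $r\ge1$ and $k\ge r/\varepsilon+r$. The implied constants depend only on $\beta$, $c$, and the multiplication routine.
\end{theorem}

The cost is $O(kN+k^{3.01})$ with classical multiplication and $O(kN+k^{2.38})$ with the Coppersmith--Winograd method. Neither term has much room for improvement. The term $kN$ is the size of the output. For an input $\operatorname{diag}(M,0)$ with $M$ positive definite of order $k$, the algorithm returns $M^{-1}$, and matrix inversion has the same exponent as matrix multiplication. Table~\ref{tab} compares the theorem with earlier results.

\begin{table}[t]
\centering\small
\begin{tabular}{lccc}
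\toprule
Method&Entries&Operations&Columns for error $(1+\varepsilon)\tau_r$\\\midrule
RPCholesky \cite{CETW,Epp}&$(k+1)N$&$O(k^2N)$&$O(r/\varepsilon+r\sqrt{\log r})$\\
Ridge leverage scores \cite{MM}&$O(kN)$&$O(k^2N)$&$O((r/\varepsilon)\log(r/\varepsilon))$\,*\\
DPP sampling \cite{ALV}&$\Ot(kN)$&$\Ot(k^{\omega-1}N)$&$r/\varepsilon+r-1$\,$^\dagger$\\\midrule
Theorem~\ref{thm:simple}&$O(kN+k^{2+\beta})$&$O(kN+k^{\omega+\beta})$&$r/\varepsilon+r$\\\midrule
Lower bound&$\Omega(kN)$&$\Omega(kN)$&$r/\varepsilon$\\\bottomrule
\end{tabular}
\caption{\textbf{Worst-case costs of column selection} for $\varepsilon\le1/2$. *With constant probability. $^\dagger$For the exact $k$-DPP, which the sampler approximates in total variation.}\label{tab}
\end{table}

\section{History and Related Work}\label{sec:history}

\subsection{Column selection from entries}
RPCholesky was analyzed in~\cite{CETW}, and Epperly~\cite{Epp} recently sharpened its error bound. Its accelerated variant~\cite{ETW} performs the same order of arithmetic in larger blocks. Recursive ridge leverage score sampling is due to Musco \& Musco~\cite{MM}. The psd approximation algorithms for the Frobenius norm~\cite{MW,BCW} also have running times that grow like $k^{\omega-1}N$ or faster.

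Some methods are faster in restricted settings. BLESS~\cite{RCCR} avoids examining every row, but its cost grows as the ridge shrinks. Garg \& Derezi\'nski~\cite{GD} compute ridge leverage scores for a class of matrices in $\Ot(\operatorname{nnz}(A)+k^\omega)$ operations, which involves reading the whole matrix. Fast rectangular multiplication~\cite{LR} lowers $k^{\omega-1}N$ to $k^{1+\beta}N$ when $N$ exceeds a large power of $k$ that depends on $\beta$.

\subsection{Determinantal sampling}
Exact samplers that avoid a full eigendecomposition appear in~\cite{DCV,CDV}; their worst-case costs involve high powers of $k$. The work closest to ours is by Anari, Liu \& Vuong~\cite{ALV}, who sample a $k$-DPP approximately in $\Ot(k^{\omega-1}N)$ operations. The Markov chain in Algorithm~\ref{alg:main} is a version of the domain sparsification chain from~\cite{AD,ALV}. Their preprocessing estimates all $N$ marginals, and this is the expensive step that the sieve replaces. We give a direct coupling proof of mixing that is suited to our implicit probabilities.

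\subsection{Origins of the ingredients}
Probes descend from Freivalds's verification of matrix products~\cite{Fre} and from stochastic trace estimation~\cite{Hut}. Splitting only the positive blocks is group testing~\cite{Dor}, and dividing by uniform variables is precision sampling~\cite{AKO}. Li, Miller \& Peng~\cite{LMP} estimate leverage scores of an explicitly given matrix by compressing blocks of rows at random. The recursion over uniform subsets comes from~\cite{CLM,MM}, and the thinning distribution is the regularized DPP of~\cite{DLM}. The new observation is that the diagonal blocks of $A$ make this kind of compression affordable from entries alone, with no loss from cancellation.

\section{Applications to Kernel Machine Learning}\label{sec:apps}

Fix a regularization parameter $\rho>0$. The \emph{ridge leverage scores} are $\ell_i=[A(A+\rho I)^{-1}](i,i)$. Given landmarks $S$ and responses $y\in\mathbb{C}^N$, \emph{restricted kernel ridge regression} \cite[\S4.2]{CETW} solves
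\begin{equation}\label{eq:krr}
M\alpha=A(S,:)\,y,\qquad M=A(S,:)A(:,S)+\rho A(S,S).
\end{equation}
Forming $M$, or an explicit factor $F$ with $\nys{S}=FF^*$, would bring back the cost $|S|^2N$. Neither is needed.

\begin{theorem}[Kernel learning in nearly linear time]\label{thm:apps}
Fix $c\ge2$. Let $A$ be psd, let $\rho>0$, and set $d=\max\{1,d(A,\rho)\}$. Without knowing $d$, an algorithm using $\Ot(dN+d^\omega)$ expected operations computes the following with probability at least $1-N^{-c}$:
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(a)] a set $S$ of size $\Ot(d)$ with $0\preceq A-\nys{S}\preceq\rho I$;
\item[(b)] numbers $\hat\ell_i$ with $\ell_i\le\hat\ell_i\le9\ell_i+48d/N$ for all $i$;
\item[(c)] a preconditioner that solves \eqref{eq:krr}, for any $y$, to relative error $\varepsilon\le1/2$ in the $M$-seminorm using $\Ot(dN\log(1/\varepsilon))$ further operations.
\end{enumerate}
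\end{theorem}

Musco \& Musco~\cite{MM} obtain guarantee (a) in $\Ot(d^2N)$ operations, and they derive from it error bounds for regression, clustering, and kernel principal component analysis. The preconditioner in (c) is that of FALKON~\cite{RCR,RCCR}. The proof appears in Section~\ref{sec:appsproof}.

\section{Theoretical Analysis}\label{sec:analysis}

We prove the following statement, which covers every choice of $L$.

\begin{theorem}[Sieved determinantal sampling]\label{thm:main}
There is an absolute constant $C_\star\ge1$ with the following property. For each $c\ge2$, there is a constant $C_1$ such that, whenever $C_1\log N\le L\le N$, Algorithm~\ref{alg:main} satisfies (b) and (c) of Theorem~\ref{thm:simple}. In expectation, it uses
\[
O(hkN+L^{C_\star}k^2)\ \text{entries}\qquad\text{and}\qquad O(h^3kN+L^{C_\star}k^\omega)\ \text{operations}.
\]
\end{theorem}

Taking $L=\lceil C_1\log N\rceil$ gives the cost $\Ot(kN+k^\omega)$. To deduce Theorem~\ref{thm:simple}, take $L=\lceil N^\gamma\rceil$ with $1/\gamma=C_\star(1+2/\beta)$, so $h=O(1)$. If $N^{C_\star\gamma}\le k^\beta$, then $L^{C_\star}=O(k^\beta)$. Otherwise, $N^{C_\star\gamma}k^2\le N^{C_\star\gamma(1+2/\beta)}=N$, so both terms containing $L$ are $O(kN)$. The hypothesis on $L$ fails only for bounded $N$, where we can sample exactly by enumeration. The last assertion of Theorem~\ref{thm:simple} follows from
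\[
(1+N^{-2})\frac{k+1}{k+1-r}\le(1+N^{-2})(1-k^{-2})\frac{k}{k-r}\le\frac{k}{k-r}\le1+\varepsilon .
\]

\subsection{Proof of Theorem~\ref{thm:main}}
Call a probability \emph{negligible} if it is at most $N^{-a}$, where $a$ can be made as large as we wish by increasing $C_1$. Each individual step of the algorithms costs $O(N^4)$ operations in the worst case, so negligible events do not affect expected costs. We may assume that $N$ and $L$ are large and that $h\le L$. Exponents written $O(1)$ are absolute constants.

The first lemma describes the sieve. An \emph{ideal sample} on $T$ has independent weights $v_i$, equal to $1/p_i$ with probability $p_i$ and zero otherwise.

\begin{lemma}[Sieve]\label{lem:sieve}
The pool of Algorithm~\ref{alg:sieve} is always contained in the support of an ideal sample with probabilities \eqref{eq:p}, and the output equals that sample except with negligible probability. Let $P=\sum_{i\in T}p_i$. The algorithm reads at most $2m|T|+m^2$ entries, and its expected number of operations is
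\[
O\bigl(h^2m|T|+L^{O(1)}(m+P)m^{\omega-1}\bigr).
\]
\end{lemma}

The next two lemmas concern ridge levels. Directly from the definition, $\mu_j(M)$ increases with $M$ in the psd order and decreases with $j$. Also, $d(M,\mu_j(M))=j$ if $\mu_j(M)>0$.

\begin{lemma}[Ridge levels]\label{lem:ridge}
For each psd matrix $Q$ and integer $j\ge1$,
\[
\mu_{j+1}(Q)\le\sigma_j(Q)\le\mu_j(Q)\qquad\text{and}\qquad\frac{\tau_j(Q)}{j+1}\le\sigma_j(Q)\le\tau_j(Q).
\]
The $j$-DPP of $Q$ contains index $i$ with probability at most $[Q(Q+\sigma_j(Q)I)^{-1}](i,i)$.
\end{lemma}

We say that weights $v$ supported in $T$ are \emph{$\lambda$-accurate for $T$} when
\begin{equation}\label{eq:acc}
\tfrac12(\Sigma_T+\lambda I)\preceq\Sigma_v+\lambda I\preceq\tfrac32(\Sigma_T+\lambda I).
\end{equation}
This property persists when $\lambda$ increases.

\begin{lemma}[Accuracy of a pool]\label{lem:pool}
Let $v$ be an ideal sample on $T$ with $p_i\ge\min\{1,\frac L2x_i^*(\Sigma_T+\lambda I)^{-1}x_i\}$. Except with negligible probability, $v$ is $\lambda$-accurate for $T$. For each fixed $j\ge1$ with $\mu_j(\Sigma_T)\ge\lambda$, except with negligible probability,
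\begin{equation}\label{eq:levels}
\mu_{3j}(\Sigma_v)\le\mu_j(\Sigma_T)\le\mu_{j/3}(\Sigma_v).
\end{equation}
\end{lemma}

Call a pair $(w,\lambda)$ \emph{admissible} if
\[
|\supp w|\le100k,\qquad\lambda\le\mu_t(\Sigma),\qquad\Sigma_w+\lambda I\preceq\tfrac32(\Sigma+\lambda I),\qquad\sum\nolimits_{i=1}^Np_i\le2L^{10}k .
\]
For such a pair, an ideal sample $v$ on $[N]$ is \emph{good} if it is $\lambda$-accurate for $[N]$ and $\mu_t(\Sigma)\le\mu_{k+1}(\Sigma_v)$. By Lemma~\ref{lem:pool} with $j=t$, it is good except with negligible probability.

\begin{lemma}[Landmarks]\label{lem:land}
Algorithm~\ref{alg:land} returns an admissible pair except with negligible probability. In expectation, it uses $O(kN+L^{O(1)}k^2)$ entries and $O(h^2kN+L^{O(1)}k^\omega)$ operations.
\end{lemma}

\begin{lemma}[Mixing]\label{lem:mix}
Given an admissible pair, the law of $S$ after step 2 of Algorithm~\ref{alg:main} is within negligible total variation distance of the $k$-DPP of $A$.
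\end{lemma}

We postpone the proofs of the lemmas and turn to the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider one pass through Algorithm~\ref{alg:main}. Lemma~\ref{lem:land} bounds the cost of step 1. Step 2 makes $O(h)$ calls to the sieve with $m=100k$ and $P\le2L^{10}k$. By Chernoff's inequality, all pools have size at most $4L^{10}k$, except with negligible probability. The dense computations therefore take $L^{O(1)}k^2$ entries and $L^{O(1)}k^\omega$ operations (Lemma~\ref{lem:dense}). Computing $\xi$ takes $O(k^2)$ entries and operations per block. Thus one pass has the stated cost.

Next, we show that rejection is rare. Write $\tau=\tau_k(A)$ and $\theta=\sigma_k(A(\Pi,\Pi))$, and let $v$ be the weights of the last pool. A weight exceeds $N^{c+2}$ only if an index with $p_i<N^{-c-2}$ is selected. This has probability at most $N^{-c-1}$. Suppose that it does not happen and that $v$ is good. Then $\lambda\le\mu_{k+1}(\Sigma_v)\le\tau_k(\Sigma_v)$ by Lemma~\ref{lem:ridge}, and \eqref{eq:acc} gives
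\[
\tau/N\le\lambda_{k+1}(\Sigma)\le2\lambda_{k+1}(\Sigma_v)+\lambda\le3\tau_k(\Sigma_v).
\]
Since $\Sigma_v\preceq N^{c+2}\Sigma_\Pi$, Lemma~\ref{lem:ridge} yields $\theta\ge\tau_k(\Sigma_\Pi)/N\ge\tau/(3N^{c+4})$. The threshold in step 4 is then at least $N^{c+2}\tau$. For an exact DPP sample, \eqref{eq:gs} gives $\E\xi\le N\tau$, so $\xi$ exceeds $N^{c+2}\tau$ with probability at most $N^{-c-1}$.

By Lemmas~\ref{lem:land} and~\ref{lem:mix}, we can choose $C_1$ so that the law of $S$ before step 4 is within $\delta=N^{-3c-9}$ of the $k$-DPP. Altogether, a pass is rejected with probability at most $3N^{-c-1}$. Restarts at most double the expected cost. Conditioning on acceptance changes the law by at most $3N^{-c-1}$, which proves (b).

It remains to bound the expected error. In every outcome, $\theta\le\tau_k(A(\Pi,\Pi))\le\tau$. Some diagonal entry of the psd residual $R$ is at least $\tr R/N$. Apply Property~\ref{prop:probe} to the block-diagonal part of $R$ to obtain
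\[
f(S):=\tr R\cdot\Prob\{\text{accept}\mid S\}\le\min\{\tr R,\ 3N^{2c+7}\tau\}.
\]
Consequently, by \eqref{eq:gs} and $\tau\le\tau_r(A)$,
\[
\E f(S)\le\frac{k+1}{k+1-r}\tau_r(A)+3N^{2c+7}\delta\tau\le(1+N^{-c-1})\frac{k+1}{k+1-r}\tau_r(A).
\]
The expected error of the final output is $\E f(S)/\Prob\{\text{accept}\}$. Since $(1+N^{-c-1})/(1-3N^{-c-1})\le1+N^{-c}$ for $N\ge8$, we obtain (c).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sieve}}
The set $\{i:s(z_i)\ge1\}=\{i:u_i\le Ls(x_i)\}$ is the support of an ideal sample, and the algorithm selects no index outside it. There are at most $h+1$ generations. By Property~\ref{prop:probe}, a block that contains an index with $s(z_i)\ge1$ is discarded with probability at most $L^{-q}$. So the probability of losing any such index is at most $N(h+1)L^{-q}$, which is negligible.

The only entries needed are those of $Q_w$, of $A(\supp w,T)$, and of the initial diagonal blocks. We read them once.

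Now condition on the $u_i$, and set $Z=\sum_{i\in T}\min\{1,s(z_i)\}$. By Markov's inequality, a block $B$ that is probed survives with probability at most
\[
\min\Bigl\{1,\ qL\sum\nolimits_{i\in B}s(z_i)\Bigr\}\le qL\sum\nolimits_{i\in B}\min\{1,s(z_i)\}.
\]
The blocks in one generation are disjoint. Thus each generation after the first has at most $qL^2Z$ blocks in expectation. Averaging over the $u_i$,
\[
\E Z=\sum\nolimits_ip_i\bigl(1+\log(1/p_i)\bigr)\le(1+\log N)P+1\le2LP+1 .
\]

In one generation, forming $b$ and $\|y\|^2$ for all the probes takes $O(qm|T|)$ operations. We invert $Q_w+\lambda I$ once, using the pseudoinverse if $\lambda=0$. We then apply the inverse to $n$ vectors in batches of $m$, at a cost of $O((n+m)m^{\omega-1})$. In the first generation, $n\le q\lceil|T|/m\rceil$, so this cost is $O(qm|T|+qm^\omega)$ because $\omega\le3$. In each later generation, $\E n\le q^2L^2(2LP+1)$. Summing over generations and using $q=O(h)$ completes the proof.\qed

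\subsection{Proof of Lemma~\ref{lem:ridge}}
If $\rank Q\le j$, all the ridge levels and $\tau_j(Q)$ vanish. The $j$-DPP is then the projection DPP on the range of $Q$, whose marginals are the diagonal entries of the projector. Assume that $\rank Q>j$, and write $\sigma=\sigma_j(Q)$.

Fix an eigenvalue $\alpha$ of $Q$. Let $e_i'$ denote the elementary symmetric polynomials of the remaining eigenvalues, so $e_i=e_i'+\alpha e_{i-1}'$. The $j$-DPP is a mixture of projection DPPs onto spans of $j$ eigenvectors, in which the eigenvector for $\alpha$ appears with probability $\pi_j=\alpha e_{j-1}'/e_j$ \cite[\S5.2]{KT}. Newton's inequality $e_{j-1}'e_{j+1}'\le(e_j')^2$ implies
\[
e_{j+1}e_{j-1}'\le e_je_j'\qquad\text{and}\qquad e_je_{j+1}'\le e_{j+1}e_j'.
\]
Equivalently, $\sigma e_{j-1}'\le e_j'$ and $e_{j+1}'\le\sigma e_j'$. Hence $e_j\ge(\alpha+\sigma)e_{j-1}'$ and $e_{j+1}\le(\alpha+\sigma)e_j'$, which give
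\[
\pi_j\le\frac{\alpha}{\alpha+\sigma}\le\pi_{j+1}.
\]
The left inequality proves the bound on the marginals. Summing over the eigenvalues gives $j\le d(Q,\sigma)\le j+1$, so $\mu_{j+1}\le\sigma\le\mu_j$.

Every set of $j+1$ eigenvalue indices contains an index larger than $j$, so $e_{j+1}\le e_j\tau_j$. The eigenvalues outside any set of $j$ indices sum to at least $\tau_j$, so $(j+1)e_{j+1}\ge e_j\tau_j$.\qed

\subsection{Proof of Lemma~\ref{lem:pool}}
Set $y_i=(\Sigma_T+\lambda I)^{-1/2}x_i$, working on the range of $\Sigma_T$ if $\lambda=0$. The matrices $(v_i-1)y_iy_i^*$ are independent and centered. They vanish when $p_i=1$ or $x_i=0$, and otherwise their norms are at most $\|y_i\|^2/p_i\le2/L$. Their variances sum to at most $(2/L)I$. By the matrix Bernstein inequality \cite[Thm.~6.1.1]{Tro}, their sum has norm above $1/2$ with probability at most $2N\mathrm{e}^{-3L/56}$. This proves \eqref{eq:acc}.

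Let $\mu=\mu_j(\Sigma_T)\ge\lambda$. If $\mu=0$, then $\rank\Sigma_v\le\rank\Sigma_T\le j$, and \eqref{eq:levels} is immediate. Otherwise, the numbers $a_i=x_i^*(\Sigma_T+\mu I)^{-1}x_i\le\|y_i\|^2$ sum to $j$. By the scalar Bernstein inequality, $\sum_iv_ia_i$ lies in $[j/2,3j/2]$, except with probability $2\mathrm{e}^{-3Lj/56}$. Using \eqref{eq:acc} at the ridge $\mu$,
\[
d(\Sigma_v,\mu)=\sum\nolimits_iv_i\,x_i^*(\Sigma_v+\mu I)^{-1}x_i\in[j/3,\,3j].
\]
This implies \eqref{eq:levels}.\qed

\subsection{Proof of Lemma~\ref{lem:land}}\label{sec:landproof}
We analyze a single attempt in three steps and then account for restarts.

\subsubsection{Step 1: The loop invariant}
Except with negligible probability, the following hold after iteration $j$, with $T=T_j$:
\begin{equation}\label{eq:inv}
v\text{ is $\lambda$-accurate for }T,\qquad\mu_{10t}(\Sigma_T)\le\lambda\le\mu_t(\Sigma_T),\qquad d(\Sigma_v,\lambda)\le3t+1 .
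\end{equation}
They hold initially with $T=\emptyset$. Suppose that they hold for $T$, and let $T'\supseteq T$ be the next set. Condition on the labels and on all earlier steps. Since $\Sigma_v+\lambda I\preceq\frac32(\Sigma_{T'}+\lambda I)$, Lemmas~\ref{lem:sieve} and~\ref{lem:pool} apply to the new weights $v'$. These are $\lambda$-accurate for $T'$, hence also accurate at the new ridge $\lambda'=\max\{\lambda,\sigma_{3t}(\Sigma_{v'})\}$.

We have $\lambda\le\mu_t(\Sigma_{T'})$ by monotonicity. So Lemma~\ref{lem:ridge} and \eqref{eq:levels} give $\sigma_{3t}(\Sigma_{v'})\le\mu_{3t}(\Sigma_{v'})\le\mu_t(\Sigma_{T'})$, which proves the upper bound on $\lambda'$. For the lower bound, either $\lambda\ge\mu_{10t}(\Sigma_{T'})$ already, or \eqref{eq:levels} applies at level $10t$ and gives
\[
\mu_{10t}(\Sigma_{T'})\le\mu_{10t/3}(\Sigma_{v'})\le\mu_{3t+1}(\Sigma_{v'})\le\sigma_{3t}(\Sigma_{v'})\le\lambda'.
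\]
The last part of \eqref{eq:inv} holds because $\lambda'\ge\mu_{3t+1}(\Sigma_{v'})$.

\subsubsection{Step 2: The sizes of the pools}
Let $T$ contain each element of a fixed set $T'$ independently with probability $\pi$. Put $K=10t$ and $G_i=x_i^*(\Sigma_T+\mu_K(\Sigma_T)I)^{-1}x_i$. We claim that
\begin{equation}\label{eq:unif}
\E\sum\nolimits_{i\in T'}\min\{1,G_i\}\le2(K+1)/\pi\le122k/\pi .
\end{equation}
The terms with $i\in T$ sum to at most $K$. For a set $U$, define $H_i(U)=x_i^*(\Sigma_U+\mu_{K+1}(\Sigma_U)I)^{-1}x_i$, so that $\sum_{i\in U}H_i(U)\le K+1$. A rank-one update raises the effective dimension by at most one. Therefore $\mu_{K+1}(\Sigma_{T\cup\{i\}})\le\mu_K(\Sigma_T)$. For $i\notin T$, the Sherman--Morrison formula gives
\[
\min\{1,G_i\}\le\frac{2G_i}{1+G_i}=2x_i^*\bigl(\Sigma_{T\cup\{i\}}+\mu_K(\Sigma_T)I\bigr)^{-1}x_i\le2H_i(T\cup\{i\}).
\]
Moreover, $\E[\mathbf 1_{i\notin T}H_i(T\cup\{i\})]=\frac{1-\pi}{\pi}\E[\mathbf 1_{i\in T}H_i(T)]$. Summing over $i$ proves \eqref{eq:unif}.

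Let $P_j$ be the sum of the probabilities in iteration $j$. When \eqref{eq:inv} holds for $T$, we have
\begin{equation}\label{eq:G}
x_i^*(\Sigma_v+\lambda I)^{-1}x_i\le2G_i .
\end{equation}
For $j\ge1$, apply \eqref{eq:unif} conditionally on $T'=T_j$, with $T=T_{j-1}$ and $\pi=1/L$. The expectation of $P_j$, restricted to the event that \eqref{eq:inv} holds so far, is at most $244L^2k$. For $j=0$, we have $\E P_0\le\E|T_0|\le1$.

\subsubsection{Step 3: Thinning}
Set $\kappa=L^{-4}$, and suppose that \eqref{eq:inv} holds for $T=T_{h-4}$. The mean size of $D$ is the trace of its marginal kernel, which is at most $k+3t+1\le20k$. We claim that, for every vector $y$,
\begin{equation}\label{eq:thin}
\E_D\,y^*(\Sigma_w+\lambda I)^{-1}y\le\kappa^{-1}y^*(\Sigma_v+\lambda I)^{-1}y .
\end{equation}
Assume first that $\lambda>0$. If $\mathcal K$ is the marginal kernel, the probability of $D$ is proportional to the corresponding principal minor of
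\[
\mathcal K(I-\mathcal K)^{-1}=\frac{\kappa}{1-\kappa}\Bigl(I+\frac{Q_v}{\kappa\lambda}\Bigr).
\]
So the law of $D$ is that of an independent Bernoulli($\kappa$) subset, reweighted by $\det(\Sigma_w+\kappa\lambda I)$. A determinant is affine along each rank-one direction. Under the Bernoulli law, therefore, $\E\det(\Sigma_w+C)=\det(\kappa\Sigma_v+C)$ for any fixed matrix $C$. Take the ratio of this identity at $C=\kappa\lambda I+yy^*$ and at $C=\kappa\lambda I$ to get
\[
\E_D\,y^*(\Sigma_w+\kappa\lambda I)^{-1}y=y^*(\kappa\Sigma_v+\kappa\lambda I)^{-1}y .
\]
This implies \eqref{eq:thin}. As $\lambda\downarrow0$, the law of $D$ converges, and Fatou's lemma gives the case $\lambda=0$.

Let $P=\sum_{i=1}^Np_i$ for the pair $(w,\lambda)$. Combine \eqref{eq:thin}, \eqref{eq:G}, the concavity of $\min\{1,\cdot\}$, and \eqref{eq:unif} with $T'=[N]$ and $\pi=L^{-4}$. The expectation of $P$, restricted to the event that \eqref{eq:inv} holds, is at most $L\cdot2L^4\cdot122kL^4=244L^9k$.

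\subsubsection{Step 4: Restarts and cost}
By Markov's inequality, an attempt restarts with probability at most $244h/L^2+1/5+244/L$, plus a negligible amount. This is less than $1/2$.

Suppose that an attempt succeeds and \eqref{eq:inv} holds. Since $\Sigma_w\preceq\Sigma_v$ and $\Sigma_T\preceq\Sigma$, the first three conditions for admissibility are met. If $P>2L^{10}k$, Chernoff's inequality and Lemma~\ref{lem:sieve} show that the test in step 4 is passed with negligible probability. So the returned pair is admissible except with negligible probability.

The sieves in the loop have $m=L^4k$, and $\sum_{j\le h-4}\E|T_j|\le2L^{-4}N$. The test has $m=100k$. The cost in Lemma~\ref{lem:sieve} is linear in the sums of probabilities, whose expectations we have bounded by $L^{O(1)}k$. All dense computations involve at most $L^4k$ indices. One attempt therefore has the stated expected cost, and the expected number of attempts is at most two.\qed

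\subsection{Proof of Lemma~\ref{lem:mix}}
At a negligible cost in total variation, we may assume that every pool is an ideal sample and that every dense DPP sample is exact. Indices with $x_i=0$ are never selected, and all others have $p_i>0$. For a set $U$, let $\nu_U$ be the $k$-DPP of $[A(i,j)/\sqrt{p_ip_j}]_{i,j\in U}$. One round replaces $S$ by a sample from $\nu_{S\cup\Pi}$.

\subsubsection{Step 1: Stationarity}
Let $S$ follow the $k$-DPP of $A$, and set $U=S\cup\Pi$. The probability of a pair $S\subseteq U$ is proportional to
\[
\det A(S,S)\prod\nolimits_{i\in U\setminus S}p_i\prod\nolimits_{i\notin U}(1-p_i).
\]
Thus the conditional law of $S$ given $U$ is $\nu_U$, and one round preserves the $k$-DPP.

\subsubsection{Step 2: An index outside a good pool is rarely selected}
Let $\Pi$ be good, with weights $v$, and let $U\supseteq\Pi$. If $\mu_t(\Sigma)>0$, then $\rank\Sigma_v>k$. If $\mu_t(\Sigma)=0$, then $\lambda=0$, and \eqref{eq:acc} gives $\rank\Sigma_v=\rank A$. In either case, all samples from $\nu_U$ have size $\min\{k,\rank A\}$.

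The matrix $\Sigma'=\sum_{i\in U}x_ix_i^*/p_i$ dominates $\Sigma_v$. Hence $\sigma_k(\Sigma')\ge\mu_{k+1}(\Sigma_v)\ge\lambda$. An index $i\in U\setminus\Pi$ has $p_i=Ls(x_i)<1$. By Lemma~\ref{lem:ridge}, accuracy, and admissibility,
\begin{equation}\label{eq:marg}
\nu_U\{i\in S\}\le\frac{x_i^*(\Sigma_v+\lambda I)^{-1}x_i}{p_i}\le\frac{2x_i^*(\Sigma+\lambda I)^{-1}x_i}{p_i}\le\frac{3s(x_i)}{p_i}=\frac3L .
\end{equation}

\subsubsection{Step 3: Contraction}
Every $k$-DPP is strongly Rayleigh~\cite{BBL,AOR}, so it has the stochastic covering property~\cite[\S2]{PP}. For a law on sets of fixed size, this property gives a coupling of the conditional laws given $i\in S$ and given $i\notin S$ in which the two sets differ by a single exchange. The law $\nu_U$ conditioned on $i\notin S$ is $\nu_{U\setminus\{i\}}$. By \eqref{eq:marg}, we can therefore couple $\nu_U$ and $\nu_{U\setminus\{i\}}$ so that the expected size of the symmetric difference is at most $6/L$.

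Run a stationary copy $\widetilde S$ of the chain with the same pools as $S$. We can pass from $S\cup\Pi$ to $\widetilde S\cup\Pi$ by at most $|S\triangle\widetilde S|$ insertions and deletions, all outside $\Pi$. When $\Pi$ is good, composing the couplings gives new states with
\[
\E|S'\triangle\widetilde S'|\le(6/L)\,|S\triangle\widetilde S| .
\]
The initial distance is at most $k$. After $q$ rounds, the copies differ with probability at most $k(6/L)^q$ plus the probability that some pool is not good. Both are negligible.\qed

\subsection{Proof of Theorem~\ref{thm:apps}}\label{sec:appsproof}
Take $L=\lceil C_1\log N\rceil$. Run steps 1 and 2 of Algorithm~\ref{alg:land}, but continue the loop up to $j=h$, where $T_h=[N]$. The analysis in Section~\ref{sec:landproof} applies unchanged. It yields \eqref{eq:inv} for $T=[N]$ at an expected cost of $\Ot(kN+k^\omega)$. Do this for $k=1,2,4,\dots$ until $\lambda\le\rho$. Once $k\ge d$, we have $\lambda\le\mu_t(\Sigma)\le\rho$. Except with negligible probability, we thus stop with $k\le2d$ and weights $v$ that are $\rho$-accurate for $[N]$. Set $S=\supp v$ and $V=\operatorname{diag}(v_i)_{i\in S}$.

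For (a), let $E$ be the orthogonal projector onto the complement of the span of $\{x_i:i\in S\}$. Then $A-\nys{S}=X^*EX$, whose norm is $\|E\Sigma E\|$. Accuracy gives $\Sigma\preceq2\Sigma_v+\rho I$, and $E\Sigma_v=0$. So the norm is at most $\rho$.

For (b), we use a diagonal estimator~\cite{BKS} on random blocks. Define
\[
G=X^*(\Sigma_v+\rho I)^{-1}X=\rho^{-1}\bigl(A-A(:,S)V^{1/2}(Q_v+\rho I)^{-1}V^{1/2}A(S,:)\bigr).
\]
Accuracy gives $\|G\|\le2$ and $\frac23\ell_i\le G(i,i)\le2\ell_i$. Assign the indices independently and uniformly to $\lceil N/k\rceil$ blocks, and draw independent random signs $\epsilon_i$. Compute $\hat g_i=\operatorname{Re}\,\epsilon_i\sum_jG(i,j)\epsilon_j$, where $j$ ranges over the block of $i$. This takes one product with $G(B,B)$ per block, or $\Ot(kN)$ expected operations in all. Moreover,
\[
\E|\hat g_i-G(i,i)|^2\le\frac kN\sum\nolimits_j|G(i,j)|^2\le\frac{2k}{N}G(i,i).
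\]
With probability at least $3/4$, the error is at most $\sqrt{8kG(i,i)/N}\le G(i,i)/2+4k/N$. Replace $\hat g_i$ by the median of $O(\log N)$ independent trials, so that this bound holds for all $i$ except with negligible probability. Then $\hat\ell_i=3(\hat g_i+4k/N)$ satisfies (b).

For (c), let $X_S=X(:,S)$ and note that $M=X_S^*(\Sigma+\rho I)X_S$. The matrix
\[
H=X_S^*(\Sigma_v+\rho I)X_S=A(S,S)VA(S,S)+\rho A(S,S)
\]
satisfies $\frac12M\preceq H\preceq\frac32M$, and $H^\dagger$ can be computed in $\Ot(d^\omega)$ operations. The right side of \eqref{eq:krr} lies in the common range of $M$ and $H$. Conjugate gradients with this preconditioner converges in $O(\log(1/\varepsilon))$ iterations, each costing $O(|S|N)$.\qed

\section{Conclusion}\label{sec:end}

The cost $k^2N$ is not intrinsic to column selection. For every psd matrix, columns that attain the DPP error bound can be found in $O(kN+k^{\omega+\beta})$ operations. Kernel ridge regression inherits a running time that is nearly linear in the number of entries it reads, apart from one dense term that does not grow with $N$.

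These are complexity results in exact arithmetic. The constants are large, we report no experiments, and the full sampler is much less simple than RPCholesky. The sieve itself is short, and it would be useful to test it inside block pivoting methods and to analyze its rounding errors. We leave open whether the $k$-DPP can be sampled exactly at the same cost.

\appendix
\section{Dense subroutines}\label{app:dense}

\begin{lemma}[Dense computations]\label{lem:dense}
Let $Q$ be a psd matrix of order $n\le N$. Each of the following tasks takes $n^\omega L^{O(1)}$ operations:
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(a)] computing $Q^\dagger$, $\rank Q$, and $\sigma_j(Q)$;
\item[(b)] sampling exactly from the DPP with a given marginal kernel $0\preceq\mathcal K\preceq I$ of order $n$;
\item[(c)] sampling from the $k$-DPP of $Q$ with negligible total variation error.
\end{enumerate}
\end{lemma}

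\begin{proof}
For (a), the pseudoinverse takes $O(n^\omega)$ operations~\cite{IMH}. The characteristic polynomial takes $O(n^\omega\log n)$ operations~\cite{KG} and supplies all the $e_j(Q)$.

For (b), use the elimination sampler of~\cite{Pou} recursively. Split the indices into halves, and sample $D_1$ from the kernel $\mathcal K_{11}$. Let $J$ be the diagonal indicator matrix of the unselected indices in the first half. The conditional marginal kernel of the second half is $\mathcal K_{22}-\mathcal K_{21}(\mathcal K_{11}-J)^{-1}\mathcal K_{12}$. The inverse exists because $|\det(\mathcal K_{11}-J)|$ is the probability of $D_1$. The recursion takes $O(n^\omega)$ operations.

For (c), we may assume that $1\le k\le\rank Q$. Rescale $Q$ so that $e_k(Q)=e_{k-1}(Q)$. By log-concavity, $e_k(Q)$ is the largest of the $e_j(Q)$. The DPP with marginal kernel $\mathcal K=Q(Q+I)^{-1}$ thus has size $k$ with probability at least $1/(n+1)$, and conditioning on this event gives the $k$-DPP of $Q$.

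Set $\eta=N^{-C_1}$ and $\mathcal K'=(1-2\eta)\mathcal K+\eta I$. A DPP is a mixture of projection DPPs in which the eigenvectors are selected independently, with the eigenvalues of the marginal kernel as probabilities~\cite[\S2.4]{KT}. So this change moves the law by at most $n\eta$, and it moves the conditioned law by $O(n^2\eta)$. The new conditioned law is the $k$-DPP of $Q'=\mathcal K'(I-\mathcal K')^{-1}$, whose spectrum lies in $[\eta,1/\eta]$.

A Hermitian matrix can be diagonalized to relative backward error $\eta^{O(1)}$ in $n^\omega\log^{O(1)}(n/\eta)$ operations~\cite{Sob}. After orthonormalizing the computed eigenvectors, we obtain an exact eigendecomposition of a matrix $\widetilde Q$ with $\|\widetilde Q-Q'\|\le\eta^2$. Then $(1-\eta)Q'\preceq\widetilde Q\preceq(1+\eta)Q'$, so the two $k$-DPPs differ by $O(k\eta)$ in total variation. Finally, select $k$ eigenvectors of $\widetilde Q$ by the $O(nk)$ dynamic program of \cite[\S5.2]{KT}, and apply (b) to the projector onto their span.
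\end{proof}

\end{document}
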